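# A converse to the Manin–Drinfeld theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every modular curve of genus at least 268, two distinct points differ by a torsion point of the Jacobian only if both are cusps. More generally, on a modular curve of genus $g$, a torsion divisor is either cuspidal or contains at least $c\,g/\log g$ non-cuspidal points, counted with multiplicity. Among the Shimura curves over all totally real fields, only finitely many have a nontrivial torsion packet. Finally, any $c\,g/(\log g)^4$ distinct CM points on a modular curve are linearly independent in its Jacobian.

## 1. Introduction

Two complex points $P,Q$ of a curve lie in the same *torsion packet* if the class of $P-Q$ is torsion. A packet is *trivial* if it is a single point. By the Manin–Drinfeld theorem, the cusps of a modular curve lie in one packet, the *cuspidal packet*.

### Previous results

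In genus at least 2 every packet is finite (Raynaud [Ra]). In genus at least 4 only finitely many packets are nontrivial (Baker–Poonen [BP]). These theorems do not identify the packets.

Coleman, Kaskel and Ribet [CKR] studied the cuspidal packet of $X_0(p)$, using Edixhoven's work on its Néron model [Ed]. Their conjecture was proved by Baker [Ba] and Tamagawa [Ta]. For $p\ge23$ that packet consists of the cusps, together with the hyperelliptic branch points when $X_0(p)$ is hyperelliptic and $p\neq37$. Baker also treated $X_0^+(p)$ and covers such as $X_0(mp)$ and $X_1(mp)$. The proofs rely on Mazur's theory of the Eisenstein ideal at prime level.

Qiu [Qi, Conjecture 4.2.4] conjectured that only finitely many modular curves have a non-cuspidal point in the cuspidal packet. He also raised the analogous problem for Shimura curves, with the Hodge class in place of the cusps.

Recently the *rational* torsion of $J_0(N)$ and $J_1(N)$ was determined in [NNWZZ], and Minamide [Mi] proved Coleman's conjecture on the ramification of Galois-stable packets. Neither result determines the packets. I know of no infinite family of modular or Shimura curves for which all packets had been determined.

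### New results

Let $\Gamma\subset\mathrm{SL}_2(\mathbb Z)$ be a congruence subgroup containing $-1$, of index $\mu$ and level $N$. We assume $N\ge3$, since smaller levels give genus zero. Let $X_\Gamma$ be the compactified modular curve, $g$ its genus and $\gamma$ its gonality over $\mathbb C$.

**Theorem 1.** *Suppose $\mu>3200$, which holds if $g\ge268$. If $P\ne Q$ are points of $X_\Gamma(\mathbb C)$ and $P-Q$ is torsion, then $P$ and $Q$ are both cusps. If $6\nmid N$, it suffices that $\mu>960$.*

This proves Qiu's conjecture, and it determines all the other packets too. It applies, for example, to $X_0(p)$ for $p\ge967$, to $X_1(p)$ and $X_{\rm ns}^+(p)$ for $p\ge47$, and to $X(p)$ for $p\ge13$.

Theorem 1 is a special case of a statement about divisors. For $D=\sum a_PP$, put $\|D\|=\sum|a_P|$, and let $D^\circ$ be the non-cuspidal part of $D$.

**Theorem 2.** *Let $\ell\nmid N$ be a prime. Let $D$ be a divisor on $X_\Gamma$ over $\mathbb C$ whose class is torsion. If $D^\circ\neq0$, then*
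$$\|D^\circ\|\ \ge\ \frac{\gamma}{\max(8,\ell+1)}\ \ge\ \frac{7\mu}{800\max(8,\ell+1)}.$$
*In particular, $\|D^\circ\|\ge c\,g/\log g$ for $g\geq 2$, with an absolute constant $c>0$.*

There are non-cuspidal principal divisors of norm $2\gamma\le g+3$. So the bound is optimal up to the logarithm, and up to a factor of 16 when $210\nmid N$. It gives an explicit Manin–Mumford theorem in high dimension: if $a+b<\gamma/\max(8,\ell+1)$, every torsion point on the subvariety $W_a-W_b$ of the Jacobian, based at a cusp, is cuspidal.

By a *Shimura curve* we mean $X_\Gamma=\Gamma\backslash\mathbb H$, where $\Gamma\ni-1$ is a congruence subgroup of the norm-one group $\mathcal O^1$ of a maximal order in a quaternion division algebra $B$. The centre of $B$ is a totally real field $F$, and $B$ is split at exactly one real place. Let $\mathcal A\ge4\pi(g-1)$ be the hyperbolic area. Let $\xi\in\mathrm{Pic}(X_\Gamma)\otimes\mathbb Q$ be the Hodge class, that is, the orbifold canonical class.

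**Theorem 3.** *Let $D\ne0$ be a divisor on a Shimura curve whose class lies in $\mathbb Q\xi$, for instance a torsion divisor. Then*
$$\|D\|\ge c\,\mathcal A^{1/50}\qquad\text{and}\qquad\|D\|\ge c_F\,\mathcal A/\log(\mathcal A+2),$$
*where $c>0$ is absolute and $c_F>0$ depends only on $F$. Hence, with finitely many exceptions over all fields $F$ together, a Shimura curve has no nontrivial torsion packet and no point with class in $\mathbb Q\xi$.*

The last theorem allows arbitrary multiplicities. We return to modular curves, with their standard models over $\mathbb Q(\zeta_N)$.

**Theorem 4.** *Let $\ell\nmid N$ be a prime, and let $P_1,\dots,P_d\in X_\Gamma(\overline{\mathbb Q})$ be distinct non-cuspidal points. The classes $[P_i-\infty]$ are linearly independent over $\mathbb Z$ in each of the following cases.*

1. *Each $P_i$ is a CM point or is defined over $\mathbb Q^{\rm ab}$, and $d<\mu/(180\,\ell^3\log_2\mu)$.*
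2. *For some embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$, each $P_i$ is defined over an extension of $\mathbb Q_\ell$ of ramification index at most $e$, and $d<\mu/(90\,e\,\ell^2\log_2\mu)$.*

Case 2 includes all points of degree at most $e$ over $\mathbb Q(\zeta_N)$. One can always take $\ell=O(\log\mu)$. The zeros of $j$ give at most $\mu$ dependent CM points, so case 1 is optimal up to logarithms. Earlier independence theorems for CM points [RS, BuP, PT] concern their images in a fixed elliptic curve. Here the curve varies and there is no condition on the discriminants.

I do not determine the packets on the finitely many curves left out by Theorems 1 and 3.

### Method

The main point is that any two Galois elements satisfy a short identity on all the torsion of the Jacobian (Lemma 5). Large gonality turns this identity of divisor classes into an identity of divisors. Galois preserves the norm of a divisor, whereas the identity contains the cyclotomic character. This forces a small torsion divisor to be defined over an abelian extension. One good prime then finishes the proof, and no information at bad primes is needed.

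Producing functions of small degree from Galois relations is an idea of Ribet, Baker and Tamagawa; see [BR]. The congruence in Step 2 of §4 is the one used for heights by Amoroso and Dvornicich [AD]. Derickx and Stoll [DS] combine gonality with Hecke operators acting on divisors; compare Lemma 7. Lemma 9 is a form of Ogg's point count [Og].

## 2. Setting

We treat modular and Shimura curves together. Put $n=[F:\mathbb Q]$ and $G=\mathrm{Gal}(\overline F/F)$, and let $\chi:G\to\widehat{\mathbb Z}^\times$ be the cyclotomic character. We use a smooth projective curve $X/F$ whose geometric components are Galois conjugate, one of them being $X_\Gamma$.

* **Modular case.** Here $F=\mathbb Q$. Take the compactified moduli curve of elliptic curves $E$ with a basis $\alpha$ of $E[N]$, and let $X$ be its quotient by the image of $\Gamma$ in $\mathrm{SL}_2(\mathbb Z/N)$. The primes not dividing $N$ are called *good*.
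* **Shimura case.** Here $X$ is the canonical model of $B^\times\backslash((\mathbb C\smallsetminus\mathbb R)\times\widehat B^\times)/K$, for a compact open subgroup $K$ chosen in §6. A prime $\mathfrak p$ is *good* if $B$ is split at $\mathfrak p$ and $K=\mathrm{GL}_2(O_{\mathfrak p})K^{\mathfrak p}$. There are no cusps.

The non-cuspidal part of a modular curve has the same adelic description, with $B=M_2(\mathbb Q)$.

Let $J=\mathrm{Pic}^0(X)$. Its points are the divisor classes of degree zero on every component. All components have the same gonality $\gamma$, so:

**(G)** *A principal divisor of norm less than $2\gamma$ is zero.*

We use the following standard facts. See [DR, KM] for modular curves, and [Ca] and [Ne, §1] for Shimura curves.

**(F1)** The centre of $\widehat B^\times$ acts through a finite abelian group $\Delta$ of $F$-automorphisms of $X$. Class field theory gives a homomorphism $G\to\Delta$, written $\sigma\mapsto\langle\sigma\rangle$. In the modular case, $\langle\sigma\rangle(E,\alpha)=(E,\chi(\sigma)\alpha)$.

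**(F2)** Let $\mathfrak p$ be a good prime of norm $q$. Then $X$ has good reduction at $\mathfrak p$. The Hecke correspondence $T_{\mathfrak p}$ has degree $q+1$, is defined over $F$, and commutes with $\Delta$. Fix a place of $\overline F$ above $\mathfrak p$ and a Frobenius element $\phi\in G$ there. With the appropriate normalizations, the Eichler–Shimura congruence says that
$$\Theta=\phi-T_{\mathfrak p}+q\langle\phi\rangle\phi^{-1}$$
sends every divisor to a divisor whose reduction is the zero divisor. In the modular case, $T_\ell(E,\alpha)=\sum_C(E/C,\alpha\bmod C)$, summed over the subgroups $C$ of order $\ell$.

**(F3)** The cusps are defined over $\mathbb Q(\zeta_N)$ and are permuted by $G$ and $\Delta$. The operator $\Theta$ kills cuspidal divisors.

The last assertion follows from (F2). At full level $N$, distinct cusps have distinct reductions, and one then pushes forward to $X$.

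## 3. Three lemmas

Write $[\sigma,\tau]=\sigma\tau-\tau\sigma$ in the group ring of $G$. The operator $\delta(\sigma)=\chi(\sigma)\langle\sigma\rangle$ acts invertibly on $J_{\rm tors}$ and commutes with $G$.

**Lemma 5.** *For all $\sigma,\tau\in G$,*
$$\sigma[\sigma,\tau]\sigma=\delta(\sigma)[\sigma,\tau]\quad\text{on }J_{\rm tors}.$$

*Proof.* Fix $k\ge1$. By Chebotarev, there is a Frobenius element $\phi$ at a good prime $\mathfrak p\nmid k$ that agrees with $\sigma$ on $J[k]$, on the $k$-th roots of unity, and in $\Delta$. Reduction is injective on $J[k]$, so (F2) gives
$$\sigma+\delta(\sigma)\sigma^{-1}=T_{\mathfrak p}\quad\text{on }J[k].$$
The right side commutes with $\tau$. Therefore
$$[\sigma,\tau]=-\delta(\sigma)[\sigma^{-1},\tau]=\delta(\sigma)\,\sigma^{-1}[\sigma,\tau]\sigma^{-1}.\qquad\square$$

We normalize $p$-adic valuations by $v(p)=1$.

**Lemma 6.** *Let $y\neq0$ be a torsion point of an abelian variety with good reduction over a $p$-adic field. Suppose that $y$ lies in the formal group and that its coordinates have valuation at least $\rho>0$. Then its order is at most $p/((p-1)\rho)$.*

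*Proof.* Write $v(y)$ for the least valuation of a coordinate. Multiplication by $p$ factors through Frobenius modulo $p$, so
$$v(py)\ge\min(v(y)+1,\ p\,v(y)).$$
The formal logarithm shows that every nonzero torsion point has valuation at most $1/(p-1)$. For such a point the minimum is $p\,v(y)$. The order of $y$ is a power $p^k$, and we obtain $p^{k-1}\rho\le v(p^{k-1}y)\le1/(p-1)$. $\square$

**Lemma 7.** *The operator $\Theta$ is injective on non-cuspidal divisors over $\overline F$.*

*Proof.* Suppose $D\ne0$ is non-cuspidal and $\Theta D=0$. The orbit of $D$ under $\phi$ and $\Delta$ is finite, and its span is stable under $T=T_{\mathfrak p}$. So all the divisors $T^kD$ are supported in one finite set. We show that this is impossible.

By the adelic description, the non-cuspidal points are partitioned into $T$-stable classes of the form
$$U\backslash\mathrm{GL}_2(F_{\mathfrak p})/\mathrm{GL}_2(O_{\mathfrak p}).$$
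Here $U\subset B^\times$ fixes a point of $\mathbb C\smallsetminus\mathbb R$, so it lies in $F$ or in a quadratic extension of $F$. Thus the points of a class are lattices modulo $U$, and $T$ sends a lattice to the sum of its $q+1$ neighbouring overlattices.

In the Bruhat–Tits tree, $U$ preserves a vertex, an edge or an apartment. Choose one such subtree for each class, and define the *depth* of a point as the distance from its lattice to that subtree.

Let $x$ be a point of $D$ of maximal depth $r$. The tree has valency $q+1\ge3$, so $Tx$ contains a point $y$ of depth $r+1$. A lattice representing $y$ has exactly one neighbouring sublattice of depth at most $r$. Hence $x$ is the only point of depth at most $r$ whose image contains $y$, and so $y$ occurs in $TD$. It follows that $T^kD$ has maximal depth $r+k$, a contradiction. $\square$

## 4. Small torsion divisors are cuspidal

Fix a good prime $\mathfrak p$, with residue characteristic $p$, norm $q$ and absolute ramification index $e$. In the modular case write $\mathfrak p=\ell$. Put
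$$M=\begin{cases}\max(8,\ \ell+1)&\text{in the modular case,}\\ \max(2\cdot6^n,\ 2e(q+1))&\text{in the Shimura case.}\end{cases}$$

**Proposition 8.** *If a divisor $D$ on $X_{\mathbb C}$ has torsion class and $M\|D^\circ\|<\gamma$, then $D^\circ=0$.*

*Proof.* Torsion classes and cusps are algebraic. So for $\sigma\in\mathrm{Aut}(\mathbb C/\overline F)$, the divisor $\sigma D-D$ is principal and has norm at most $2\|D^\circ\|$. It vanishes by (G). Thus $D$ is defined over $\overline F$.

**Step 1: $D$ is defined over $F^{\rm ab}$.**

Let $m\le n$ be the index of $\chi(G)$ in $\widehat{\mathbb Z}^\times$. Let $u\in\widehat{\mathbb Z}^\times$ have component $(-3)^m$ at 2 and component $2^m$ at every odd prime. As $u$ is an $m$-th power, we can choose $\sigma\in G$ with $\chi(\sigma)=u$.

The element $u$ is a root of
$$(t-2^m)(t-(-3)^m)=t^2+at+b.$$
We have $|b|=6^m>1+|a|$ and $1+|a|+|b|\le M$. In the modular case this polynomial is $t^2+t-6$.

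Let $\Omega$ be the finite orbit of the divisor $D$ under $G\times\Delta$. Every commutator $c=[\tau,\tau']$ kills cuspidal divisors, by (F3). Hence
$$\|cD'\|\le2\|D^\circ\|\qquad\text{for all }D'\in\Omega.\tag{1}$$

Put $s=\langle\sigma\rangle^{-1}$, and let $c=[\sigma,\tau]$ with $\tau\in G$ arbitrary. Lemma 5 says that $s\sigma c\sigma=uc$ on $J_{\rm tors}$. So for every $D'\in\Omega$ the divisor
$$(s^2\sigma^2c\sigma^2+a\,s\sigma c\sigma+b\,c)D'$$
is principal. By (1), its norm is at most $2M\|D^\circ\|<2\gamma$, so it is zero.

Let $R=\max_{D'\in\Omega}\|cD'\|$. Since $s$ and $\sigma$ preserve norms, we obtain $|b|R\le(1+|a|)R$. Hence $R=0$. Thus $\sigma$ commutes with all of $G$ on $\Omega$, and therefore also on the subgroup $A\subset J_{\rm tors}$ generated by the classes of the elements of $\Omega$.

Now let $c=[\tau,\tau']$ be any commutator. On $A$ we have $[\sigma\tau,\tau']=\sigma c$. Lemma 5 for the pairs $(\tau,\tau')$ and $(\sigma\tau,\tau')$ gives
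$$\tau c\tau=\delta(\tau)c,\qquad\sigma^3\tau c\tau=\delta(\sigma)\delta(\tau)\sigma c\qquad\text{on }A.$$
Consequently $wc=uc$ on $A$, where $w=s\sigma^2$. So for $D'\in\Omega$ the divisor $(w^2+aw+b)cD'$ is principal. It vanishes by (1) and (G). Taking norms gives
$$|b|\,\|cD'\|\le(1+|a|)\|cD'\|,$$
so $cD'=0$. Thus $G$ acts on $\Omega$ through an abelian quotient.

**Step 2: $D$ is unramified at $\mathfrak p$.**

Let $L_0$ be the completed maximal unramified extension of $F_{\mathfrak p}$. Let $L_i=L_0(\lambda_i)$ be the Lubin–Tate tower, where $\lambda_i$ is a primitive division point of level $i$. For $F_{\mathfrak p}=\mathbb Q_\ell$ one can take $\lambda_i=\zeta_{\ell^i}-1$.

For $i\geq1$ the ring of integers of $L_i$ is $O_{L_0}[\lambda_i]$. An element $\tau\in\mathrm{Gal}(L_i/L_{i-1})$ translates $\lambda_i$ by a division point of level at most one. Hence
$$v(\tau z-z)\ \ge\ v(\lambda_1)=\frac1{e(q-1)}\qquad\text{for all }z\in O_{L_i}.\tag{2}$$

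By Step 1 and local class field theory, $D$ is defined over some $L_i$. Take $i$ minimal, suppose $i\ge1$, and let $\tau\in\mathrm{Gal}(L_i/L_{i-1})$.

The class of $D$ is an $O_{L_i}$-point of the abelian scheme extending $J$. By (2) and Lemma 6, the class of $(\tau-1)D$ has order
$$k\le\frac{pe(q-1)}{p-1}\le M.$$
In the modular case the middle term equals $\ell$.

The cusps are unramified, so the principal divisor $k(\tau-1)D$ has norm at most $2M\|D^\circ\|$. By (G), $\tau D=D$. This holds for all such $\tau$, contradicting the minimality of $i$. So $D$ is defined over $L_0$.

**Step 3: $D^\circ=0$.**

The divisor $\Theta D=\Theta D^\circ$ is defined over $L_0$. Its class is torsion and reduces to zero by (F2). By Lemma 6 with $\rho=1/e$, the order $k$ of this class is at most $pe/(p-1)$.

In the modular case, $k=1$ for odd $\ell$ and $k\le2$ for $\ell=2$. In both the modular and Shimura cases, therefore, $k(q+1)\le M$. The principal divisor $k\Theta D^\circ$ has norm at most
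$$2k(q+1)\|D^\circ\|<2\gamma.$$
So $\Theta D^\circ=0$, and Lemma 7 gives $D^\circ=0$. $\square$

## 5. Modular curves

We use two published bounds:
$$\gamma\ge\frac{7\mu}{800}\quad\text{(Abramovich [Ab])},\qquad N\le\mu\quad\text{(Larcher [La])}.$$
The genus formula also gives $\mu>12(g-1)$.

**Proof of Theorem 2.** The displayed inequalities are Proposition 8 and Abramovich's bound. If $\ell$ is the least prime not dividing $N$, then the product of the primes below $\ell$ is at most $N\le\mu$. Chebyshev's estimate gives $\ell=O(\log\mu)$, and the last assertion follows. $\square$

**Lemma 9.** *Let $\ell\nmid N$. Every component $C$ of $X_{\overline{\mathbb F}_\ell}$ has gonality at least*
$$\frac{(\ell-1)\mu}{12(\ell^2+1)}\ \ge\ \frac{\mu}{12(\ell+3)}.$$
*The same bound holds for $\gamma$.*

*Proof.* The points of $C$ above a supersingular curve $E$ are the orbits of $\mathrm{Aut}(E)/\{\pm1\}$ on a set of size $\mu$. The mass formula $\sum_E1/|\mathrm{Aut}(E)|=(\ell-1)/24$ therefore gives at least $(\ell-1)\mu/12$ supersingular points on $C$.

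For supersingular $E$, the square of Frobenius is multiplication by $\ell$ up to isomorphism. So the morphism $\psi=\langle\phi\rangle^{-1}\mathrm{Fr}^2$, which has degree $\ell^2$, fixes all these points. In particular it preserves $C$.

Let $f:C\to\mathbb P^1$ have degree $k>0$. The maps $f$ and $f\circ\psi$ have different degrees, $k$ and $\ell^2k$. So they agree at no more than $(\ell^2+1)k$ points. This proves the bound for $C$. It holds for $\gamma$ because gonality cannot increase under specialization. $\square$

**Proof of Theorem 1.** By Theorem 2, it suffices to find $\ell\nmid N$ with $\gamma>2\max(8,\ell+1)$. Take the least prime $\ell\nmid N$.

* If $\ell\le3$ and $\mu>960$, Lemma 9 gives $\gamma\ge\mu/60>16$.
* If $\ell\le13$ and $\mu>3200$, Abramovich's bound gives $\gamma>28$.
* If $\ell\ge17$, the prime preceding $\ell$ is at least 13 and exceeds $\ell/2$. So $\mu\ge N>1155\,\ell$, and $\gamma>10\,\ell$. $\square$

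**Two consequences.** First, let $X_\Gamma$ be as in Theorem 1, with a model over a number field $k$ for which the set of cusps is Galois stable. If $P$ is non-cuspidal and a nonzero multiple of $[P-\infty]$ is $k$-rational, then $P$ is $k$-rational. Indeed, $\sigma P-P$ is torsion for every $\sigma$ fixing $k$.

Second, the conclusion of Theorem 1 holds for all Atkin–Lehner quotients of $X_0(N)$ once $N$ is large. The pullback of $P-Q$ to $X_0(N)$ has norm at most $2^{\omega(N)+1}=N^{o(1)}$, so Theorem 2 applies.

## 6. Shimura curves

We prove Theorem 3. Let $\widehat\Gamma$ be the closure of $\Gamma$ in $\widehat{\mathcal O}^1$. Call a prime $\mathfrak p$ *bad* if $B$ is ramified there or $\mathrm{SL}_2(O_{\mathfrak p})\not\subset\widehat\Gamma$. Write $q_{\mathfrak p}$ for its norm and $d_F$ for the discriminant of $F$. In this section, implied constants are absolute unless a subscript indicates otherwise.

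We use three published results.

* The Yang–Yau inequality [YY] gives $\gamma\ge\lambda_1\mathcal A/(8\pi)$, where $\lambda_1$ is the first positive Laplace eigenvalue. For congruence groups $\lambda_1\ge3/16$, by Jacquet–Langlands and Gelbart–Jacquet [Vi]. So $\gamma\gg\mathcal A$.
* Shimizu's formula (see [Bo]) is
$$\mathcal A=8\pi\zeta_F(2)\,\frac{d_F^{3/2}}{(4\pi^2)^n}\,[\mathcal O^1:\Gamma]\prod_{\mathfrak p\mid\mathrm{disc}B}(q_{\mathfrak p}-1).$$
* Odlyzko's bound [Od] for totally real fields gives $d_F\gg60^n$.

### Choosing the model

Let $\mathfrak p$ be a prime that is not bad. Then $\Gamma$ contains the principal congruence subgroup of some level $\mathfrak n_0$ prime to $\mathfrak p$. By Chevalley's theorem [Ch], there is a multiple $\mathfrak n$ of $\mathfrak n_0$, prime to $\mathfrak p$, such that every unit congruent to 1 modulo $\mathfrak n$ is the square of a unit congruent to 1 modulo $\mathfrak n_0$.

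Put $K=\widehat\Gamma K(\mathfrak n)$, where $K(\mathfrak n)\subset\widehat{\mathcal O}^\times$ is the principal congruence subgroup. Any $\beta\in B^\times\cap K$ has reduced norm $\varepsilon^2$ for a unit $\varepsilon\equiv1\pmod{\mathfrak n_0}$, and then $\beta/\varepsilon\in\Gamma$. So $X_\Gamma$ is a component of the curve $X$ of level $K$, and $\mathfrak p$ is good for $X$.

With $M$ as in §4, we claim that every divisor $D$ as in Theorem 3 satisfies
$$\|D\|\ge\gamma/(2M).\tag{3}$$

The span of the Hodge classes of the components is stable under Galois, $\Delta$ and $T_{\mathfrak p}$. At sufficiently small level this holds because these classes are canonical and the correspondences are étale. The general case follows by pushforward.

Suppose (3) fails. If $\sigma\in\mathrm{Aut}(\mathbb C/F)$ preserves the component $X_\Gamma$, then $\sigma D-D$ is torsion, so it vanishes by Proposition 8. Thus $D$ is defined over the field of definition of that component, which is unramified at $\mathfrak p$.

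The class of $\Theta D$ lies in the span of the Hodge classes, and by (F2) it has degree zero on each component. So it is torsion. The argument of Step 3 now gives $D=0$, a contradiction. This proves (3).

### Finding a small good prime

We first show that
$$\mathcal A\ \ge\ \frac{d_F^{3/2}}{(4\pi^2)^n}\prod_{\mathfrak p\text{ bad},\ q_{\mathfrak p}\ge5}q_{\mathfrak p}^{1/5}.\tag{4}$$

Let $\Sigma$ be the set of primes in this product at which $B$ is split, and put $V=\mathbb C[\widehat{\mathcal O}^1/\widehat\Gamma]$. By strong approximation, $\dim V=[\mathcal O^1:\Gamma]$.

For $\mathfrak p\in\Sigma$, the normal subgroup $\mathrm{SL}_2(O_{\mathfrak p})$ fixes no coset. So its invariants in $V$ have dimension at most $\frac12\dim V$.

Every nontrivial irreducible representation of $\mathrm{SL}_2(O_{\mathfrak p})$ has dimension at least $(q_{\mathfrak p}-1)/2$. Indeed, it contains a nontrivial character of the upper unipotent subgroup, and that character has at least $(q_{\mathfrak p}-1)/2$ conjugates under the diagonal torus.

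Decompose $V$ into irreducible representations of $\prod_{\mathfrak p\in\Sigma}\mathrm{SL}_2(O_{\mathfrak p})$. These are tensor products. Averaging the logarithms of their dimensions, weighted by dimension, gives
$$\log\dim V\ge\frac12\sum_{\mathfrak p\in\Sigma}\log\frac{q_{\mathfrak p}-1}2.$$
For $q\ge5$ we have $q-1\geq((q-1)/2)^{1/2}\ge q^{1/5}$. So Shimizu's formula gives (4).

For fixed $F$, inequality (4) and the prime ideal theorem provide a prime that is not bad and has norm $\ll_F\log(\mathcal A+2)$. Then (3) gives the second bound of Theorem 3.

For the uniform bound, let $p$ be the least rational prime lying below a prime $\mathfrak p$ that is not bad. Since $eq\le q^e\le p^n$, we have $M\le3\max(6,p)^n$. By (3), it suffices to prove
$$\max(6,p)^n\ll\mathcal A^{49/50}.\tag{5}$$

If $p\le11$, then (4) and Odlyzko's bound give $\mathcal A\gg11.7^n$. This suffices because $11.7^{49/50}>11$.

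If $p\ge13$, let $R$ be the product of the primes $r$ with $5\le r<p$. Every prime $\mathfrak r$ of $F$ dividing $R$ is bad. If $\mathfrak r$ has ramification index $e_{\mathfrak r}$, the different is divisible by $\mathfrak r^{e_{\mathfrak r}-1}$. Hence $d_F\prod_{\mathfrak r\mid R}q_{\mathfrak r}\ge R^n$. By (4),
$$\mathcal A\ge\frac{d_F^{13/10}R^{n/5}}{(4\pi^2)^n}\gg(5R^{1/5})^n.$$

So (5) follows from the inequality $5^5R\ge p^{250/49}$. This holds for $p=13$, where $R=385$. Passing from $p\ge13$ to the next prime $p'<3p/2$ multiplies the left side by $p$ and the right side by less than 8. So it holds for all $p\ge13$.

This proves the first bound of Theorem 3. The finiteness assertion follows because there are only finitely many conjugacy classes of arithmetic Fuchsian groups of bounded area [Bo]. $\square$

## 7. Linear independence

We return to the modular case and work over $\mathbb C_\ell$, with ring of integers $O$ and maximal ideal $\mathfrak m$. On each residue disc choose a coordinate $t$ defined over $W(\overline{\mathbb F}_\ell)$, identifying the disc with $\mathfrak m$.

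The part of an effective divisor in a residue disc is the zero divisor of a monic polynomial in $t$. For a positive integer $E$, call two effective divisors *$E$-congruent* if, in every residue disc, the coefficients of their polynomials differ by elements of valuation at least $1/E$.

The next lemma replaces (G) when the multiplicities are unbounded.

**Lemma 10.** *Let $D=\sum_jn_j(A_j-A_j')$, where $n_j\in\mathbb Z$ and $A_j,A_j'$ are $E$-congruent effective divisors. Put $S=\sum_j\deg(A_j+A_j')$. If $D$ has torsion class and*
$$12(\ell+3)\,SE\log_2\mu<\mu,$$
*then $D=0$.*

*Proof.* Suppose $D\ne0$. Put $Z=\sum_j(A_j+A_j')$ and $k=\lfloor E\log_2\mu\rfloor$. The hypothesis gives $kS<\mu/(12(\ell+3))\le\mu/60$. In particular,
$$k-1>E\log_2(kS).\tag{6}$$

Write $D_z$ for the part of $D$ in the residue disc $z$. It has degree zero. For a function $f$ on $z$, let $f(D_z)$ be the sum of the values of $f$ on $D_z$, with multiplicities.

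For a holomorphic differential $\omega$, define $\int_D\omega$ by evaluating formal primitives on each $D_z$ and summing. This is the abelian logarithm of $[D]$ paired with $\omega$ [Co], so it vanishes. We construct $\omega$ for which it does not.

Let $h$ be the polynomial of $Z$ in the disc $z$.

*Claim. If $\eta\in h^kO[[t]]\,dt$, then $\int_{D_z}\eta=f(D_z)$ for some $f\in\mathfrak m[t]$.*

Let $a_j,a_j'$ be the polynomials of $A_j,A_j'$ in $z$. The sets $\{v(a_j)\ge1/E\}$ and $\{v(a_j')\ge1/E\}$ coincide. This set is a finite disjoint union of closed discs. By the non-archimedean Rouché theorem, each of them contains equally many zeros of $a_j$ and $a_j'$.

Take the maximal discs among all these, as $j$ varies. They are disjoint and contain all the zeros of $h$, and $D$ has degree zero on each of them.

Let $V=\{v(t-Q)\ge\rho\}$ be one of these discs, and let $H$ be the minimum of $v(h)$ on $V$. Then
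$$1/E\le H\le S\rho.$$
The upper bound holds because each linear factor of $h$ contributes at most $\rho$.

Write $\eta=\sum_{i\ge1}c_i(t-Q)^{i-1}dt$. We have $v(c_i)\ge0$ and $v(c_i)+(i-1)\rho\ge kH$. Put $x=(t-Q)/\varpi$, where $v(\varpi)=\rho$. A primitive of $\eta$ on $V$ is
$$\Phi=\sum_{i\ge1}\frac{c_i\varpi^i}{i}\,x^i.$$
With $y=\max(i/S,k)$, its $i$-th coefficient has valuation at least
$$\max(i\rho,kH)-\log_2i\ \ge\ H+\Bigl(\frac{y-1}E-\log_2(yS)\Bigr).$$
The bracket is convex in $y$, nonpositive at $y=1$, and positive at $y=k$ by (6). So it is positive for all $y\ge k$, and it tends to infinity. Thus $\Phi$ converges on $V$ and has Gauss valuation greater than $H$ there.

Factor $h=h_1h_2$ into monic polynomials, where $h_1$ has degree $m$ and contains exactly the zeros in $V$. On $V$, the polynomial $h_2$ is invertible and has constant valuation $H-m\rho$. So $\Phi/h_2$ has Gauss valuation greater than $m\rho$.

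Divide $\Phi/h_2$ by the monic polynomial $\varpi^{-m}h_1\in O[x]$. The remainder $r$ has degree less than $m$ in $x$ and Gauss valuation greater than $m\rho$. Hence $r\in\mathfrak m[t]$.

The polynomial $h_2r\in\mathfrak m[t]$ agrees with $\Phi$ at the zeros of $h$ in $V$, and it vanishes at the other zeros of $h$. Summing these polynomials over all $V$ proves the claim.

Now choose a disc $z_0$ and a polynomial $f_0\in O[t]$ for which $\nu=v(f_0(D_{z_0}))$ is as small as possible. The minimum exists because only the class of $f_0$ modulo $h$ matters. It is finite because $D\neq0$.

By Lemma 9, $\deg(kZ)=kS$ is less than the gonality of every component of the special fibre. Riemann–Roch and Nakayama's lemma then show that the integral holomorphic differentials surject onto the sections of $\Omega^1$ restricted to the closure of $kZ$.

So there is an integral $\omega$ with $\omega\equiv df_0\pmod{h^k}$ on $z_0$ and $\omega\equiv0\pmod{h^k}$ on the other discs. By the claim, $\int_D\omega$ is $f_0(D_{z_0})$ plus terms of valuation greater than $\nu$. It is therefore nonzero, a contradiction. $\square$

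**Proof of Theorem 4.** Suppose that $D=\sum a_i(P_i-\infty)$ is principal. We first prove the following statement.

(∗) *Suppose $D^\circ=\sum_jn_jC_j$, where the $C_j$ are effective divisors of total degree at most $d$, each defined over a field of absolute ramification index at most $e$. If $90\,e\,\ell^2d\log_2\mu<\mu$, then $D^\circ=0$.*

We have $\Theta D=\sum_jn_j(A_j-A_j')$, where
$$A_j=\phi C_j+\ell\langle\phi\rangle\phi^{-1}C_j,\qquad A_j'=T_\ell C_j.$$
Each of the divisors $\phi C_j$, $\langle\phi\rangle\phi^{-1}C_j$ and $T_\ell C_j$ is defined over a field of ramification index at most $e$. So in each residue disc, all the non-leading coefficients of its polynomial have valuation at least $1/e$. By (F2), $A_j$ and $A_j'$ have the same degree in each residue disc. They are therefore $e$-congruent.

Here $S\le2(\ell+1)d$, and $24(\ell+1)(\ell+3)\le90\ell^2$. So Lemma 10 gives $\Theta D^\circ=\Theta D=0$, and Lemma 7 proves (∗).

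Case 2 is (∗) with $C_j=P_j$.

For case 1, let $L$ be the compositum of the quadratic extensions of $\mathbb Q_\ell$. Its residue field has $\ell^2$ elements. Its ramification index $e_L$ is 2 for odd $\ell$ and 4 for $\ell=2$. By the theory of complex multiplication, all the $P_i$ are defined over $L^{\rm ab}$.

Let $L_0\subset L_1\subset\cdots$ be the tower of Step 2 in §4, now formed over $L$. Let $i$ be minimal such that $D$ is defined over $L_i$. Write $D^\circ=\sum_jn_jC_j$, where the $C_j$ are Galois orbits over $L_i$. Their total degree is at most $d$.

Suppose $i\ge1$, and let $\tau\in\mathrm{Gal}(L_i/L_{i-1})$. By (2), the divisors $\tau C_j$ and $C_j$ are $E$-congruent for
$$E=e_L(\ell^2-1)\le3\ell^2.$$
Apply Lemma 10 to the principal divisor $(\tau-1)D=\sum_jn_j(\tau C_j-C_j)$. Here $S\le2d$, so $12(\ell+3)SE\le180\,\ell^3d$, and the hypothesis of the lemma holds. We obtain $\tau D=D$ for all such $\tau$, contradicting the minimality of $i$.

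Thus $i=0$. Now (∗) applies with $e=4$, because $360\ell^2\le180\ell^3$. Hence $D^\circ=0$, and all the $a_i$ vanish. $\square$
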